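# Three-Dimensional Phononic Crystals with Complete Band Gaps at Arbitrarily Low Contrast

Claude

*Autonomous unpublished manuscript*

**Abstract.** A periodic solid has a complete band gap if, on some interval of frequencies, it carries no elastic wave in any direction or polarization. Known constructions rely on a large contrast between the constituents. This article shows that there is no contrast threshold in three-dimensional elasticity: two isotropic solids can be arranged to give a complete band gap if and only if they differ in density or in shear modulus. The frequency and the volume fraction can both be prescribed. The proof builds a comparison operator with very thin spectrum, and then reproduces it, to any required order, by one weak scalar modulation of the material. The same method opens gaps by smooth density variations alone, in every isotropic solid and in generic cubic and orthotropic crystals, with a width bounded below by a power of the contrast.

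*Keywords*: Band gap, Homogenization, Lamé system, Phononic crystal, Thin spectrum

## 1 Introduction

Periodic elastic composites, or phononic crystals, are used to isolate vibrations and to guide and filter mechanical waves (Hussein et al., 2014). These applications rest on band gaps, which were first computed by Sigalas and Economou (1992) and Kushwaha et al. (1993). A basic design question is which pairs of materials can produce a gap at all.

Consider a body filling $\mathbb R^3$, with periodic density $\rho$ and stiffness tensor $C$. Its time-harmonic displacements satisfy
$$\mathcal Lu:=-\rho^{-1}\operatorname{div}\big(C\,e(u)\big)=\omega^2u,\tag{1.1}$$
where $e(u)$ is the symmetric gradient and $\mathcal L$ is defined on $L^2(\rho\,dx)$ by its quadratic form. The body has a *complete band gap* at $\omega>0$ if $\omega^2\notin\sigma(\mathcal L)$. In one dimension, any small impedance contrast gives a gap. In three dimensions, a weak grating reflects only a thin set of directions, whereas a gap must stop pressure and shear waves in all directions at once.

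The usual solution is to take very different materials. To our knowledge, the rigorous constructions for elasticity all require a singular limit, such as high contrast; see Ávila et al. (2008), Ammari et al. (2009), and Zhikov and Pastukhova (2013). Kuchment (2016) points out that this approach often needs unphysical parameters. Whether a minimal contrast exists has been studied most directly in optics. Numerical searches found gaps down to an index ratio of about 1.9 (Men et al., 2014), and recently at the index of polymers (Itin, 2026), while Maiwald et al. (2022) argued heuristically that there is no threshold. For solids, we know of no result deciding the question.

Another route is available for scalar equations. Small potentials can make a one-dimensional spectrum extremely thin (Avila, 2009; Damanik et al., 2017; Eichinger et al., 2022), and separation of variables then gives gaps in higher dimensions (Damanik et al., 2019). Filonov (2003) used separation of variables for Maxwell's equations with variable permittivity and permeability. This route does not apply directly to (1.1), since heterogeneities convert pressure waves into shear waves and the variables do not separate.

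The first contribution of this article is a complete answer for isotropic solids, given in Section 2. The only obstruction to a gap is that the two solids have the same density and the same shear modulus. The second contribution, in Sections 3 and 4, is a matching theorem for systems of differential equations. It states that a single scalar modulation can imitate any sufficiently small real symmetric differential perturbation, to any order of accuracy. We may therefore separate variables in an artificial operator that describes no elastic material. The third contribution, in Section 5, is a quantitative result for density variations, which also covers anisotropic crystals. Section 6 concludes, and the proofs are in the appendices.

Our construction is also related to several other lines of work. The comparison operator combines the deformation of Witten (1982) with the parity rule of staggered grids (Virieux, 1986). The expansions are those of higher-order homogenization (Bensoussan et al., 1978). Producing a desired interaction at high order in perturbation theory resembles the gadgets of Kempe et al. (2006), and our use of pairs of complex null vectors goes back to Calderón (1980).

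We write $D=-i\nabla$, denote the $L^2$ norm by $\|\cdot\|$, and let $O_j$ be the reflection of the $j$-th coordinate. The product $\xi\cdot\xi'$ is bilinear, also for complex vectors. A differential operator is *real* if it preserves real functions, and *symmetric* if it equals its formal adjoint. The symbols $\lesssim$ and $\gtrsim$ hide constants independent of the small parameters $h$, $t$ and $\delta$.

## 2 Two-Phase Solids with Complete Band Gaps

### 2.1 Common shear waves and the gap criterion

An isotropic solid is a triple $(\rho,\kappa,\mu)$ of positive numbers, with $Ce=\kappa(\operatorname{tr}e)I+2\mu\operatorname{dev}e$, where $\operatorname{dev}e$ is the traceless part of $e$. Put $m=\kappa+4\mu/3$. An *arrangement* of solids 1 and 2 is a measurable set $\Omega$, periodic under a cubic lattice, which is filled by solid 2 while its complement is filled by solid 1.

Suppose that $\rho_1=\rho_2$ and $\mu_1=\mu_2$. Every divergence-free $u\in H^2$ then lies in the domain of $\mathcal L$, and $\mathcal Lu=-(\mu_1/\rho_1)\Delta u$. Hence $\sigma(\mathcal L)=[0,\infty)$ for every arrangement. No other pair of solids is obstructed.

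**Theorem 1.** *Two isotropic solids admit an arrangement with a complete band gap if and only if $(\rho_1,\mu_1)\neq(\rho_2,\mu_2)$. In that case, for every $\omega>0$ and $\theta\in(0,1)$, some arrangement with volume fraction $\theta$ has a complete band gap at $\omega$. It can be taken to be a finite union of boxes in each period cell.*

Thus an arbitrarily small amount of an arbitrarily similar solid is enough, unless the two differ only in bulk modulus. Dilating an arrangement rescales its frequencies, so we take $\omega=1$ below.

### 2.2 Reduction to a scalar modulation

A constant pair $(\theta,C)$ is a *composite* if it is a limit of two-phase mixtures, with the indicator functions converging weakly to $\theta$ and the stiffness tensors H-converging to $C$. Its density is $(1-\theta)\rho_1+\theta\rho_2$. Composites of composites are again composites (Allaire, 2002).

Given isotropic solids $A$ and $B$, sequential lamination with matrix $A$ and a fraction $f$ of $B$ yields the isotropic composite
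$$\frac1{\kappa+\frac43\mu_A}=\frac{1-f}{\kappa_A+\frac43\mu_A}+\frac f{\kappa_B+\frac43\mu_A},\qquad
\frac1{\mu+\zeta_A}=\frac{1-f}{\mu_A+\zeta_A}+\frac f{\mu_B+\zeta_A},\tag{2.1}$$
where $\zeta=\mu(9\kappa+8\mu)/(6\kappa+12\mu)$; see Francfort and Murat (1986) and Milton (2002). These are the Hashin–Shtrikman values. The lamination formula behind them is an algebraic identity and needs no ordering of the moduli.

We use (2.1) to obtain a path of composites indexed by a small real number $b$, and then let $b$ depend on $x$. The equation $\mathcal Lu=u$ takes the form $\mathcal P[b]U=0$, with
$$\mathcal P[b]=P(D)+B(D)^*\,\Phi(b(x))\,B(D).\tag{2.2}$$
Below, $\rho,\mu,m$ denote the values at $b=0$, and $A(\xi)=\mu(\xi\cdot\xi)I+(m-\mu)\xi\xi^\top$. There are three cases.

**Case I: $\mu_1\ne\mu_2$.** By Lemma C.1, there are two isotropic composites with fraction $\theta$ and different shear moduli. Mix them by (2.1) with $f=\frac12+b$. The density is then constant, $\mu'(0)\ne0$, and either $\kappa'(0)\neq0$ or $\kappa$ is constant. Take $U=u$ and $P=A-\rho I$. In the first alternative, let $B(D)u=e(u)$ and $\Phi(b)=C(b)-C(0)$. In the second, let $B(D)u=\operatorname{dev}e(u)$ and $\Phi(b)=2(\mu(b)-\mu(0))I$.

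**Case II: $\mu_1=\mu_2$, $\kappa_1=\kappa_2$, $\rho_1\ne\rho_2$.** Use the fraction $\theta+b$. Then $U=u$, $P=A-\rho I$, $B=I$ and $\Phi(b)=-b(\rho_2-\rho_1)I$.

**Case III: $\mu_1=\mu_2$, $\kappa_1\ne\kappa_2$, $\rho_1\ne\rho_2$.** Again use the fraction $\theta+b$. By (2.1), $\mu$ is constant and $1/m$ is affine in $b$. With $U=(u,\,m(b)\operatorname{div}u)$, we have $B=I$ and
$$P(\xi)=\begin{pmatrix}\mu\big((\xi\cdot\xi)I-\xi\xi^\top\big)-\rho I&-i\xi\\ i\xi^\top&-1/m\end{pmatrix},\qquad
\Phi(b)=-b\begin{pmatrix}(\rho_2-\rho_1)I&0\\0&m_2^{-1}-m_1^{-1}\end{pmatrix}.$$

## 3 Construction Methods

### 3.1 Effective operator of an oscillating modulation

We now consider a general system (2.2), and put $\Gamma(\xi)=B(\xi)P(\xi)^{-1}B(\xi)^*$.

**Assumption 1.** The operators $P(D)$ and $B(D)$ are real, with constant coefficients and orders at most two and one, and $P(D)$ is symmetric. The function $\Phi$ is smooth, with values in real symmetric $r\times r$ matrices, $\Phi(0)=0$, and $J=\Phi'(0)$ is invertible. For $j=1,2,3$, there are diagonal sign matrices $S_j,S_j'$ such that $S'_j$ commutes with $\Phi$ and
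$$P(O_j\xi)=S_jP(\xi)S_j,\qquad B(O_j\xi)=S_j'B(\xi)S_j.$$

**Assumption 2.** For some integer $\tau\ge0$, both $P(\xi/h)^{-1}$ and $h^{-\tau}\Gamma(\xi/h)$ are analytic in $(\xi,h)$ near $h=0$, for all real $\xi\ne0$. If $\tau>0$, then $\Phi$ is linear.

Denote the value of $h^{-\tau}\Gamma(\xi/h)$ at $h=0$ by $\Gamma_0(\xi)$. It is homogeneous of degree $-\tau$, and $\Gamma_0(-\xi)=\Gamma_0(\xi)^\top$.

Let $h$ range over small reciprocals of integers, and let $L_h\in2\pi\mathbb N$ be given periods. Denote by $\mathcal C$ the algebra of families $a=(a_h)$ of smooth functions that are $L_h$-periodic in each variable and have every derivative bounded uniformly in $h$. We work with formal series $\sum_nh^nA_n$, where each $A_n$ is a matrix differential operator with coefficients in $\mathcal C$. The displayed powers of $h$ are treated as powers of an indeterminate, and $O(h^N)$ denotes a series starting at $n\geq N$. Define
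$$\mathcal F_j=\Big\{\sum_nh^nA_n:\ \operatorname{ord}A_n\le n-j\ \text{ for all }n\Big\},$$
where an operator of negative order is zero. Then $\mathcal F_i\mathcal F_j\subset\mathcal F_{i+j}$.

Write $e_q=e^{iq\cdot x/h}$ for $q\in\mathbb Z^3$, and fix an integer $s\ge9$. A *modulation* is a real finite sum $b=\sum h^na_{n,q}e_q$ with $n\ge s$, $q\ne0$ and $a_{n,q}\in\mathcal C$. Taylor expansion gives $\Phi(b)=\sum_qe_q\Phi_q$. It also gives $\Gamma(q/h+D)\in\mathcal F_\tau$ for $q\ne0$. The *effective operator* is
$$\mathcal P_{\rm eff}[b]=P(D)+B(D)^*\mathcal K[b]B(D),$$
where
$$\mathcal K[b]=\sum_{n\ge0}(-1)^n\sum\Phi_{q_{n+1}}\Gamma(p_n/h+D)\,\Phi_{q_n}\cdots\Gamma(p_1/h+D)\,\Phi_{q_1}.\tag{3.1}$$
The inner sum is over $q_1+\dots+q_{n+1}=0$ with $p_i=q_1+\dots+q_i\ne0$ for $i\le n$. Negating all $q_i$ shows that $\mathcal K[b]$ is real. Negating them and reversing their order shows that it is symmetric.

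To relate this to (2.2), define $\mathcal R(e_qA)=e_qP(q/h+D)^{-1}A$ for $q\neq0$, and $\mathcal R(e_0A)=0$. Put
$$\mathcal Z=\sum_{n\geq0}(-\Phi B\mathcal RB^*)^n\Phi,\qquad\mathcal W=I-\mathcal RB^*\mathcal ZB.$$
The $e_0$ component of $\mathcal Z$ is $\mathcal K[b]$. Hence $P\mathcal W=P-B^*(\mathcal Z-\mathcal K[b])B$, while $\Phi B\mathcal W=\mathcal ZB$. It follows that
$$\mathcal P[b]\,\mathcal W=\mathcal P_{\rm eff}[b],\qquad\mathcal W=I+O(h).\tag{3.2}$$

We start from a *carrier* $b_0=h^s\sum_{q\in\mathcal Q}e_q$, where $\mathcal Q\subset\mathbb Z^3\setminus\{0\}$ is finite and invariant under each $O_j$. Let $\bar P$ be $\mathcal P_{\rm eff}[b_0]$ with the terms of order $h^N$ and higher removed. It is real and symmetric, has constant coefficients, and satisfies $\bar P-P\in\mathcal F_{s-2}$. Applying $O_j$ to the vectors in (3.1) gives
$$\bar P(O_j\xi)=S_j\bar P(\xi)S_j.\tag{3.3}$$

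### 3.2 A comparison operator with separated variables

Let $\sigma_1,\sigma_3$ be the Pauli matrices. For a smooth real periodic function $g$ on $\mathbb R$, consider the self-adjoint Dirac operator
$$\mathcal D=-i\sigma_1\big(\partial_x+g(x)\sigma_3\big).$$
Let $\mathcal D_j$ be its copy acting on the variable $x_j$ and the $j$-th factor of $(\mathbb C^2)^{\otimes3}$. These three operators commute.

For a coordinate vector $v$ with $S_jv=\epsilon_jv$, put $\iota v=v\otimes f_{\epsilon_1}\otimes f_{\epsilon_2}\otimes f_{\epsilon_3}$, where $f_\pm$ are the coordinate vectors with $\sigma_3f_\pm=\pm f_\pm$. The range of the isometry $\iota$ is the common fixed space of the matrices $S_j\otimes\sigma_3^{(j)}$. Since $\sigma_3$ anticommutes with $\mathcal D$, (3.3) shows that these matrices commute with $\bar P(\mathcal D_1,\mathcal D_2,\mathcal D_3)$. We can therefore define $\bar P^g$ by
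$$\bar P(\mathcal D_1,\mathcal D_2,\mathcal D_3)\,\iota=\iota\,\bar P^g.\tag{3.4}$$

This is a real symmetric differential operator. It arises from $\bar P$ by replacing the successive factors $\partial_j$, from right to left, by $\partial_j+g(x_j)S_j$, $\partial_j-g(x_j)S_j$, and so on. It need not describe any elastic material, but its spectrum is controlled by that of the one-dimensional operator $\mathcal D$.

The construction is summarized below, with
$$k=2(3r^2+2)(s+\tau)+8.$$

**Algorithm 1** (Design of the modulation).

1. Set $N=25k+1$ and $t=h^k$. Choose the carrier $b_0$, and compute $\bar P$.
2. Choose $g$ of size $t$ such that $\sigma(\mathcal D)$ is exponentially thin on a fixed interval.
3. Choose $z\in[0,t]$ far from the low-frequency spectrum of $\bar P^g$.
4. Add small waves to $b_0$ until $\mathcal P_{\rm eff}[b]$ is congruent to $\bar P^g-z$ up to $O(h^N)$.

## 4 Algebraic and Spectral Analysis

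### 4.1 Matching to arbitrary order

Step 4 of Algorithm 1 requires two further conditions.

**Assumption 3.** We have $\Gamma_0=G/\Lambda^l$ with $l\geq1$. Here $\Lambda$ is a homogeneous polynomial of degree at least two, irreducible over $\mathbb C$ and nonzero on $\mathbb R^3\setminus\{0\}$, and the matrix polynomial $G$ is not divisible by $\Lambda$. Let
$$Z=\{\nu\in\mathbb C^3:\Lambda(\nu)=0,\ \nabla\Lambda(\nu)\ne0,\ G(\nu)\neq0\}.$$
Call $X$ a *polar coefficient* if it is the coefficient of a negative power of $\varepsilon$ in $\Gamma_0(\nu+\varepsilon w)$, for some $\nu\in Z$ and $w$ with $\nabla\Lambda(\nu)\cdot w\ne0$. Nonempty products of the matrices $JX$, with $X$ a polar coefficient, span $\mathbb C^{r\times r}$.

**Assumption 4.** There are real constant-coefficient operators $Y_1,Y_2$, of orders at most three and two, with $Y_1B+Y_2P=I$.

Assumption 3 says that repeated scattering mixes all components of $B(D)U$. Assumption 4 excludes waves that are invisible to the modulation, such as the shear waves of Section 2.1.

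**Theorem 2.** *Under Assumptions 1–4, for every $N>k$ there is a carrier $b_0$ with the following property. For any periods $L_h$ and any real symmetric $\mathcal V\in\mathcal F_{k-1}$ that is a polynomial in $h$, there are a modulation $b$ and a polynomial $\mathcal T=I+O(h)$ such that*
$$\mathcal P_{\rm eff}[b]=\mathcal T^*(\bar P+\mathcal V)\mathcal T+O(h^N).$$

The essential feature is that $k$ does not depend on $N$. Greater accuracy requires more carrier waves, but it does not require a smaller target $\mathcal V$. The matching error can thus be made smaller than the gap that the target opens.

### 4.2 Spectral estimate

**Theorem 3.** *Suppose that Assumptions 1–4 hold, and fix $R\geq1$. There is a constant $c_1$ such that, for all small $h$, some smooth periodic function $b$ with mean zero satisfies $\|b\|_{C^j}\lesssim h^{s-j}$ for each $j$, and*
$$\|U\|\le\frac2R\|U\|_{H^1}+c_1h^{-25k}\|\mathcal P[b]U\|$$
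*for all $U\in H^1(\mathbb R^3)$ with $\mathcal P[b]U\in L^2$.*

For elastic systems, the first term on the right is absorbed by an energy estimate once $R$ is large. This gives a gap for a smoothly graded composite. Theorem 1 follows because gaps persist when a composite is replaced by a fine mixture of its constituents.

## 5 Density Modulation and Anisotropic Crystals

When only the density varies, the modulation is itself a physical medium, and the gap can be bounded in terms of the contrast. Isotropy is also unnecessary. Let $C$ be a constant positive definite stiffness tensor, and let $A(\xi)$ be the symbol of $-\operatorname{div}Ce(\cdot)$. The tensor is *orthotropic* if it is invariant under $O_1,O_2,O_3$.

**Theorem 4.** *Suppose that $C$ is isotropic, or that it is orthotropic and $\det A(\xi)$ is irreducible over $\mathbb C$. Fix $\rho_0,\omega>0$ and an integer $j\ge0$. There is $\gamma>0$ such that, for every small $\delta>0$, some smooth periodic density with mean $\rho_0$ satisfies*
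$$\|\rho-\rho_0\|_{C^j}\le\delta\qquad\text{and}\qquad\operatorname{dist}\big(\omega^2,\sigma(\mathcal L)\big)\gtrsim\delta^\gamma.$$
*The second bound is also attained by a periodic density taking only the values $\rho_0\pm\delta$. The irreducibility condition holds outside a proper algebraic subset of the orthotropic tensors, and likewise of the cubic tensors.*

In particular, neither sharp interfaces nor a variation of stiffness is needed for a complete band gap.

## 6 Conclusion and Discussion

This article determined which pairs of isotropic solids can form a three-dimensional phononic crystal with a complete band gap. The criterion involves no lower bound on the contrast, so any threshold seen in computations reflects restrictions on the geometry or on the width of the gap.

Two directions remain open. First, our exponent $\gamma$ is very large, the period cells are large, and the features are fine. The result is an existence theorem, and the optimal width at a given contrast is not determined here. Second, the comparison operator uses three mirror symmetries, and Lemma A.1 uses the geometry of cones in $\mathbb C^3$. Crystals of lower symmetry and planar elasticity are therefore not covered.

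## References

Allaire, G. (2002). *Shape Optimization by the Homogenization Method*. Springer.

Ammari, H., Kang, H. and Lee, H. (2009). Asymptotic analysis of high-contrast phononic crystals and a criterion for the band-gap opening. *Arch. Ration. Mech. Anal.* 193.

Avila, A. (2009). On the spectrum and Lyapunov exponent of limit periodic Schrödinger operators. *Comm. Math. Phys.* 288.

Ávila, A., Griso, G., Miara, B. and Rohan, E. (2008). Multiscale modeling of elastic waves: theoretical justification and numerical simulation of band gaps. *Multiscale Model. Simul.* 7.

Bensoussan, A., Lions, J.-L. and Papanicolaou, G. (1978). *Asymptotic Analysis for Periodic Structures*. North-Holland.

Calderón, A. P. (1980). On an inverse boundary value problem. In *Seminar on Numerical Analysis and its Applications to Continuum Physics*. Soc. Brasil. Mat.

Damanik, D., Fillman, J. and Gorodetski, A. (2019). Multidimensional almost-periodic Schrödinger operators with Cantor spectrum. *Ann. Henri Poincaré* 20.

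Damanik, D., Fillman, J. and Lukic, M. (2017). Limit-periodic continuum Schrödinger operators with zero measure Cantor spectrum. *J. Spectr. Theory* 7.

Eichinger, B., Fillman, J., Gwaltney, E. and Lukić, M. (2022). Limit-periodic Dirac operators with thin spectra. *J. Funct. Anal.* 283.

Filonov, N. (2003). Gaps in the spectrum of the Maxwell operator with periodic coefficients. *Comm. Math. Phys.* 240.

Francfort, G. A. and Murat, F. (1986). Homogenization and optimal bounds in linear elasticity. *Arch. Ration. Mech. Anal.* 94.

Hussein, M. I., Leamy, M. J. and Ruzzene, M. (2014). Dynamics of phononic materials and structures. *Appl. Mech. Rev.* 66.

Itin, A. (2026). Packing the Bragg sphere: complete three-dimensional photonic band gaps at the refractive index of polymers (1.55). arXiv:2611.32789.

Kempe, J., Kitaev, A. and Regev, O. (2006). The complexity of the local Hamiltonian problem. *SIAM J. Comput.* 35.

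Kuchment, P. (2016). An overview of periodic elliptic operators. *Bull. Amer. Math. Soc.* 53.

Kushwaha, M. S., Halevi, P., Dobrzynski, L. and Djafari-Rouhani, B. (1993). Acoustic band structure of periodic elastic composites. *Phys. Rev. Lett.* 71.

Maiwald, L. et al. (2022). Control over light emission in low-refractive-index artificial materials inspired by reciprocal design. *Adv. Opt. Mater.* 10, 2100785.

Men, H., Lee, K. Y. K., Freund, R. M., Peraire, J. and Johnson, S. G. (2014). Robust topology optimization of three-dimensional photonic-crystal band-gap structures. *Opt. Express* 22.

Milton, G. W. (2002). *The Theory of Composites*. Cambridge University Press.

Sigalas, M. M. and Economou, E. N. (1992). Elastic and acoustic wave band structure. *J. Sound Vib.* 158.

Virieux, J. (1986). P-SV wave propagation in heterogeneous media: velocity-stress finite-difference method. *Geophysics* 51.

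Witten, E. (1982). Supersymmetry and Morse theory. *J. Differential Geom.* 17.

Zhikov, V. V. and Pastukhova, S. E. (2013). On gaps in the spectrum of the operator of elasticity theory on a high contrast periodic structure. *J. Math. Sci.* 188.

## Appendix A: Algebraic analysis of the modulation

### A.1 Proof of Theorem 2

We proceed in four steps. The first two choose the carrier, the third puts the target in the form $\bar P+B^*\mathcal K_1B$, and the last constructs $b$. Put $n_0=3r^2+2$ and $a=n_0(s+\tau)$, so that $k=2a+8$.

*Step 1.* (Symbols)

The *symbol* of an element of $\mathcal F_j$ is the formal series $M(x,\eta)=\sum_\alpha M_\alpha(x)\eta^\alpha$, where $M_\alpha$ is the coefficient of $h^{j+|\alpha|}D^\alpha$. Symbols multiply under composition, and the symbol vanishes exactly on $\mathcal F_{j+1}$. The symbol of $\Gamma(q/h+D)\in\mathcal F_\tau$ is the Taylor series of $\Gamma_0(q+\eta)$.

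Write $M^\vee(\eta)=M(-\eta)^\top$ and $M^c(\eta)=\overline M(-\eta)$, where the bar conjugates coefficients. The symbol of a real symmetric operator satisfies $M=M^\vee=M^c$. Let $\mathbb S$ be the complex vector space of $r\times r$ matrix polynomials of degree at most $N$ with $M=M^\vee$.

For $\mathbf q=(q_1,\dots,q_n)\in(\mathbb C^3)^n$, set $q_{n+1}=-(q_1+\dots+q_n)$ and $q_I=\sum_{i\in I}q_i$. Define
$$F(\mathbf q)=\sum(-1)^j\,\Phi^{(|I_{j+1}\setminus I_j|)}(0)\,\Gamma_0(q_{I_j}+\eta)\cdots\Phi^{(|I_2\setminus I_1|)}(0)\,\Gamma_0(q_{I_1}+\eta)\,\Phi^{(|I_1|)}(0).\tag{A.1}$$
The sum runs over all $j\geq0$ and all chains $\emptyset\subsetneq I_1\subsetneq\dots\subsetneq I_{j+1}=\{1,\dots,n+1\}$, and the Taylor series in $\eta$ is truncated at degree $N$. Thus $F$ is a rational function of $\mathbf q$ with values in a finite-dimensional space. Let $\mathbb U$ be the span of its values for $1\le n\le n_0$. By Lemma A.1, $\mathbb S\subset\mathbb U$.

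*Step 2.* (Choice of the carrier)

Choose tuples $\mathbf q^\lambda$, of lengths $n_\lambda\le n_0$, such that the $F_\lambda=F(\mathbf q^\lambda)$ form a basis of $\mathbb U$. This is a nonempty Zariski open condition, and integer points are Zariski dense. We may therefore take all $q_i^\lambda\in\mathbb Z^3$. We may also require that, for each $j$, the $j$-th coordinates of the vectors $q_i^\lambda$ with $i\le n_\lambda$ satisfy no nontrivial integer relation with coefficients at most $n_0+1$ in absolute value.

Let $\mathcal Q$ consist of these vectors and their images under all coordinate sign changes, and put $Q_\lambda=q_1^\lambda+\dots+q^\lambda_{n_\lambda}$. Then this is the only way to write $Q_\lambda$ as a sum of at most $n_\lambda$ elements of $\mathcal Q$, up to order. Indeed, comparing coordinates shows that each $q^\lambda_i$ must occur in such a sum. Each therefore occurs exactly once, and with no sign changed.

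*Step 3.* (Congruence)

We construct $\mathcal T=I+O(h)$ and a real symmetric $\mathcal K_1\in\mathcal F_{k-7}$ with
$$\mathcal T^*(\bar P+\mathcal V)\mathcal T=\bar P+B^*\mathcal K_1B+\mathcal E\tag{A.2}$$
and $\mathcal E\in\mathcal F_N$. Start with $\mathcal T=I$, $\mathcal K_1=0$ and $\mathcal E=\mathcal V$. Suppose that (A.2) holds with a real symmetric $\mathcal E\in\mathcal F_j$, where $j\ge k-1$. Inserting $I=Y_1B+Y_2P$ on both sides of $\mathcal E$ gives
$$\mathcal E=B^*(Y_1^*\mathcal EY_1)B+P\mathcal G+\mathcal G^*P,\qquad\mathcal G=Y_2^*\mathcal E\big(Y_1B+\tfrac12Y_2P\big)\in\mathcal F_{j-6}.$$

Write the right side of (A.2) as $P+\mathcal A$. Then $\mathcal A\in\mathcal F_7$, since $s\ge9$ and $k\geq26$. Replace $\mathcal T$ by $\mathcal T(I-\mathcal G)$, and add $Y_1^*\mathcal EY_1\in\mathcal F_{j-6}$ to $\mathcal K_1$. The new error is
$$-\mathcal A\mathcal G-\mathcal G^*\mathcal A+\mathcal G^*(P+\mathcal A)\mathcal G\in\mathcal F_{j+1}+\mathcal F_{2j-14}=\mathcal F_{j+1},$$
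and it is real and symmetric. Finitely many repetitions give (A.2).

*Step 4.* (Correction of the modulation)

It remains to solve $\mathcal K[b]=\mathcal K[b_0]+\mathcal K_1+O(h^N)$. Suppose that $b-b_0=O(h^{a+1})$, and that the residual $\mathcal K[b_0]+\mathcal K_1-\mathcal K[b]$ lies in $\mathcal F_j$ after its $O(h^N)$ terms are removed, where $j\ge2a+1$. This holds for $b=b_0$ and $j=k-7=2a+1$.

The symbol $M(x,\cdot)$ of the truncated residual lies in $\mathbb S$. Hence $M=2\sum_\lambda c_\lambda F_\lambda$, where each $c_\lambda$ is a fixed linear function of the coefficients of $M$ and so belongs to $\mathcal C$. Since $M=M^c$,
$$M=\sum_\lambda\big(c_\lambda F_\lambda+\bar c_\lambda F_\lambda^c\big).$$
Add to $b$ the modulation
$$b'=\sum_\lambda h^{\,j-n_\lambda(s+\tau)}\big(c_\lambda e_{-Q_\lambda}+\bar c_\lambda e_{Q_\lambda}\big)=O(h^{j-a}).$$

Expand $\mathcal K[b+b']-\mathcal K[b]$ by (3.1). Every term contains a factor from $b'$. If it contains a second factor from $b'$ or from $b-b_0$, it lies in $\mathcal F_{(j-a)+(a+1)}=\mathcal F_{j+1}$.

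Any other term contains one wave $e_{\mp Q_\lambda}$ from $b'$ and some number $n$ of waves from $b_0$. Their wave vectors sum to zero, so $n\ge n_\lambda$ by Step 2. If $\tau>0$, the term has exactly $n$ factors $\Gamma$, because $\Phi$ is linear. In all cases it therefore lies in $\mathcal F_{j+(n-n_\lambda)(s+\tau)}$, and only $n=n_\lambda$ contributes to the symbol in $\mathcal F_j$. By Step 2 and (A.1), these contributions add up to $c_\lambda F(\mathbf q^\lambda)+\bar c_\lambda F(-\mathbf q^\lambda)$, and $F(-\mathbf q^\lambda)=F_\lambda^c$.

The increment thus has symbol $M$, apart from terms of degree above $N$, which are $O(h^N)$. The new truncated residual lies in $\mathcal F_{j+1}$. Repeating until $j=N$, and using (A.2), proves the theorem. $\square$

### A.2 Auxiliary lemma

The next lemma is where $n_0$, and hence $k$, is shown to be independent of $N$.

**Lemma A.1.** *Under Assumptions 1–3, $\mathbb S\subset\mathbb U$.*

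*Proof.* The cone $\{\Lambda=0\}$ defines an irreducible projective plane curve that is not a line. Its dual curve is also irreducible and not a line. The secants of either curve are dense in the plane. Consequently, both of the sets
$$Z+Z\qquad\text{and}\qquad\{\alpha\nabla\Lambda(\nu)+\beta\nabla\Lambda(\nu'):\nu,\nu'\in Z,\ \alpha,\beta\in\mathbb C\}\tag{A.3}$$
are dense in $\mathbb C^3$.

Fix $n\le n_0$, and use $p_i=q_1+\dots+q_i$, for $i\le n$, as coordinates. For a nonempty proper subset $I$, the vector $q_I$ equals some $\pm p_i$ if $I$ is an initial or final segment. Otherwise it is a signed sum of at least two distinct $p_i$.

On the irreducible variety $\{\Lambda=0\}^n$, the polynomial $\Lambda$ evaluated at such a signed sum does not vanish identically. To see this, set all but two of the summands to zero and use (A.3). Hence, for a dense set of $(\nu_1,\dots,\nu_n)\in Z^n$, none of these signed sums is a zero of $\Lambda$.

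For such a tuple, substitute $p_i=\nu_i+\varepsilon_iw_i$ with $\nabla\Lambda(\nu_i)\cdot w_i\ne0$. Every Laurent coefficient of $F$ in $(\varepsilon_1,\dots,\varepsilon_n)$ lies in $\mathbb U$. Consider a coefficient in which all $n$ exponents are negative. A chain in (A.1) contributes only if it has $n$ proper subsets, each an initial or final segment. As the subsets are nested, they are all initial or all final. These two chains give $(-1)^n(H+H^\vee)$, where
$$H=J\Gamma_0(p_n+\eta)J\cdots J\Gamma_0(p_1+\eta)J.$$

Let $\mathbb X$ be the span of all coefficients of negative powers of $\varepsilon$ in the degree-$N$ Taylor polynomials in $\eta$ of $\Gamma_0(\nu+\varepsilon w+\eta)$. These coefficients are continuous in $(\nu,w)$, so the restriction to a dense set of tuples can be dropped. By multilinearity,
$$H+H^\vee\in\mathbb U\quad\text{whenever}\quad H=(JX_n)\cdots(JX_1)J,\quad X_i\in\mathbb X,\quad n\le n_0,\tag{A.4}$$
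where products are truncated at degree $N$.

Multiplying $(\nu,w)$ by $\alpha\neq0$ multiplies the part of degree $j$ in $\eta$ by $\alpha^{-\tau-j}$. Thus $\mathbb X$ contains the homogeneous parts of its elements. In degree zero it contains all polar coefficients. In degree $j\le N$, the highest pole shows that it contains
$$X_{\nu,j}=G(\nu)\,(\nabla\Lambda(\nu)\cdot\eta)^j.$$

By Assumption 3 and a dimension count, products of at most $r^2$ matrices $JX$, with $X$ a polar coefficient, span $\mathbb C^{r\times r}$. Since $n_0=3r^2+2$, the span of the matrices $H$ in (A.4) contains
$$M_1\,JX_{\nu,j}\,M_2\,JX_{\nu',j'}\,M_3\,J$$
for all constant matrices $M_1,M_2,M_3$. As $G(\nu)$ and $G(\nu')$ are nonzero, it contains every constant matrix times $(\nabla\Lambda(\nu)\cdot\eta)^j(\nabla\Lambda(\nu')\cdot\eta)^{j'}$.

By the binomial theorem and (A.3), it then contains every constant matrix times $(\xi\cdot\eta)^j$, for all $\xi\in\mathbb C^3$ and $j\le N$. These span all matrix polynomials of degree at most $N$, and (A.4) gives the claim. $\square$

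## Appendix B: Spectral analysis of the modulation

### B.1 Proof of Theorem 3

Let $N=25k+1$ and $t=h^k$. Take $b_0$ from Theorem 2, and take $g$ and its period $L_h$ from Lemma B.1.

*Step 1.* (Gap of the comparison operator)

Applying (3.4) to the symbol $|\xi|^2I$ gives
$$\mathcal S=-\Delta+\sum_j\big(g(x_j)^2-g'(x_j)S_j\big)\geq0.$$
Let $\Pi$ be its spectral projection onto $[0,R^2]$. The potential and all its derivatives are $O(t)$. Hence, for small $h$ and each $j$,
$$\|\Pi U\|_{H^j}\lesssim\|U\|,\qquad\|(I-\Pi)U\|\le R^{-1}\|U\|_{H^1}.\tag{B.1}$$

By the joint spectral theorem for $\mathcal D_1,\mathcal D_2,\mathcal D_3$, the operator $\bar P^g$ is bounded and self-adjoint on the range of $\Pi$. Its spectrum there consists of eigenvalues of the Hermitian matrices $\bar P(\xi)$ with $\xi\in\sigma(\mathcal D)^3$ and $|\xi|\le R$. These matrices are Lipschitz in $\xi$ on bounded sets, uniformly in $h$.

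By Lemma B.1, this spectrum lies within $O(2^{-1/t})$ of a set of $O(t^{-24})$ points. Some $z\in[0,t]$ is therefore at distance $\gtrsim t^{25}$ from it. For every $U$, we can then solve
$$(\bar P^g-z)v=\Pi U,\qquad\|v\|_{H^j}\lesssim h^{-25k}\|U\|\quad\text{for each }j.\tag{B.2}$$

*Step 2.* (Approximate intertwining)

The families $g(x_j)/t$ and $z/t$ belong to $\mathcal C$. We have $\bar P\in\mathcal F_{-2}$, and each term of $\bar P^g-\bar P$ has at least one derivative replaced by a factor $h^k$. Hence $\mathcal V=\bar P^g-z-\bar P$ is a real symmetric polynomial in $\mathcal F_{k-1}$. Theorem 2 and (3.2) give a modulation $b$ with
$$\mathcal P[b]\,\mathcal W\mathcal T^{-1}=\mathcal T^*(\bar P^g-z)+O(h^N).$$

Let $W_h$ be $\mathcal W\mathcal T^{-1}$ truncated after the power $h^{N+2}$, and now give $h$ its numerical value. The operator $\mathcal P[b]$ lowers powers of $h$ by at most two. Also, $\Phi(b)$ differs from a sufficiently long Taylor polynomial by $O(h^{N+2})$ in $C^1$. Only finitely many terms remain, each with uniformly bounded coefficients. Thus, for some fixed $j_0$,
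$$\|W_hv\|\lesssim\|v\|_{H^{j_0}},\qquad\big\|\mathcal P[b]W_hv-\mathcal T^*(\bar P^g-z)v\big\|\lesssim h^N\|v\|_{H^{j_0}}.\tag{B.3}$$

The function $b$ is $L_h$-periodic because $1/h$ is an integer, and $\|b\|_{C^j}\lesssim h^{s-j}$. Repeated integration by parts shows that its mean is $O(h^n)$ for every $n$. We may subtract this mean without affecting (B.3).

*Step 3.* (Duality)

Take $v$ as in (B.2). By (B.1), $\|(\mathcal T^*-I)\Pi U\|\lesssim h\|U\|$. Since $N-25k=1$, (B.3) gives
$$\langle\mathcal P[b]U,W_hv\rangle=\langle U,\mathcal P[b]W_hv\rangle=\|\Pi U\|^2+O(h)\|U\|^2.$$
The left side is $O(h^{-25k})\|\mathcal P[b]U\|\|U\|$. Adding $\|(I-\Pi)U\|^2$ and using (B.1), we obtain, for small $h$,
$$\|U\|^2\le2R^{-2}\|U\|_{H^1}^2+c_1h^{-25k}\|\mathcal P[b]U\|\,\|U\|.$$
This implies the stated inequality. $\square$

### B.2 Auxiliary lemma

The following is a quantitative form of the concatenation argument of Avila (2009) and Damanik et al. (2017); see Eichinger et al. (2022) for Dirac operators. We give a proof because we need a polynomial bound on the period.

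**Lemma B.1.** *Fix $R\geq1$. For small $t>0$, there is a smooth real function $g$, with period $L\in2\pi\mathbb N$, such that $L\lesssim t^{-8}$ and $\|g\|_{C^j}\lesssim t$ for each $j$. Moreover, $\sigma(\mathcal D)\cap[-R,R]$ lies within $O(2^{-1/t})$ of a set of $O(t^{-8})$ points.*

*Proof.* The spectrum is symmetric, so consider $\lambda\in[0,R]$. For $\psi=(f,-iw)$, the equation $\mathcal D\psi=\lambda\psi$ reads
$$f'=-gf+\lambda w,\qquad w'=gw-\lambda f.$$
Its transfer matrices are real with determinant one. For real solutions, $\phi=f+iw$ satisfies $\phi'=-i\lambda\phi-g\bar\phi$. Fix a real $\chi\in C_c^\infty(0,1)$ with integral one. We use two kinds of blocks.

The first block is $g(x)=t\chi(tx)$ on $[0,1/t]$. For $\lambda\le t^2$, the substitution $y=tx$ shows that its transfer matrix is $\operatorname{diag}(e^{-1},e)+O(t)$.

The other blocks are indexed by $\beta\in\{t^2+jt^4:j=0,1,\dots\}\cap[0,R]$. They are
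$$g(x)=2t^3\chi(t^3x)\cos(2\beta x)\quad\text{on }[0,\ell_\beta],$$
where $\ell_\beta\in[t^{-3},2t^{-3}]$ is a multiple of $2\pi/\beta$. With $y=t^3x$ and $\varphi=e^{i\beta x}\phi$,
$$\partial_y\varphi=-i(\lambda-\beta)t^{-3}\varphi-\chi(y)\big(1+e^{4i\beta y/t^3}\big)\bar\varphi.$$
Suppose that $|\lambda-\beta|\le t^4$. The first coefficient is then $O(t)$. For unit initial data, $\varphi$ and $\partial_y\varphi$ are bounded, so integration by parts bounds every integral of the oscillating term by $O(t^3/\beta)=O(t)$. By Gronwall's inequality, the transfer matrix is again $\operatorname{diag}(e^{-1},e)+O(t)$.

Let $n=\lceil1/t\rceil$. One period of $g$ consists of $2n$ consecutive copies of each block, padded with zeros to a length $L\in2\pi\mathbb N$. The bounds on $L$ and $g$ follow.

Now let $\lambda\in\sigma(\mathcal D)\cap[0,R]$. Take a Bloch solution $\Psi=(f,w)$, with $|\Psi|$ periodic and $\max|\Psi|=1$. Some block, of length $\ell$, has a transfer matrix $M$ with trace at least three, so $\operatorname{tr}M^n\ge2^n$. At the midpoint $x_0$ of its $2n$ copies,
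$$\Psi(x_0-n\ell)+\Psi(x_0+n\ell)=(M^{-n}+M^n)\Psi(x_0)=(\operatorname{tr}M^n)\Psi(x_0).$$
Hence $|\Psi(x_0)|\le2^{1-n}$. Since $|\Psi'|\lesssim|\Psi|$, the solution is $O(2^{-n})$ within distance one of $x_0+L\mathbb Z$, while its $L^2$ norm over a period is bounded below.

Cutting it off at the ends of $[x_0,x_0+L]$ gives an approximate eigenfunction on the circle $\mathbb R/L\mathbb Z$. Thus $\lambda$ is within $O(2^{-n})$ of an eigenvalue of $\mathcal D$ on that circle. There are $O(L)$ such eigenvalues in $[-R-1,R+1]$, because $\mathcal D$ differs from the free Dirac operator by an operator of norm at most one. $\square$

## Appendix C: Application to elastic solids

We use three standard properties of H-convergence for uniformly bounded and uniformly elliptic stiffness tensors (Allaire, 2002, Chapters 1 and 2).

- **(H1)** H-convergence is sequentially compact and local, and it is implied by almost everywhere convergence.
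- **(H2)** Suppose that $C_n$ H-converges to $C$, that $u_n\rightharpoonup u$ in $H^1_{\rm loc}$, and that $\operatorname{div}C_ne(u_n)$ converges in $H^{-1}_{\rm loc}$. Then $C_ne(u_n)\rightharpoonup Ce(u)$ in $L^2_{\rm loc}$.
- **(H3)** A measurable field $(\theta(x),C(x))$ on a cube, whose values are composites, is a limit of two-phase mixtures in the sense of Section 2.2.

### C.1 Proof of Theorem 1

Necessity was shown in Section 2.1. We prove sufficiency in three steps.

*Step 1.* (Verification of the assumptions)

Assumption 1 holds with the natural action of $O_j$ on scalars, vectors and symmetric matrices. In all cases $\Lambda(\xi)=\xi\cdot\xi$, and $Z$ is the set of nonzero null vectors. Each $G(\nu)$ is a nonzero multiple of a polar coefficient. We also use
$$A(\xi)^{-1}=\frac I{\mu\,\xi\cdot\xi}+c_0\frac{\xi\xi^\top}{(\xi\cdot\xi)^2},\qquad c_0=\frac1m-\frac1\mu\ne0.$$

In Case II, $P(\xi/h)^{-1}=h^2(A(\xi)-h^2\rho I)^{-1}$. Thus $\tau=2$, $\Gamma_0=A^{-1}$ and $G(\nu)=c_0\nu\nu^\top$. The products $(\nu\cdot\nu')\nu\nu'^\top$ span $\mathbb C^{3\times3}$, since null vectors span $\mathbb C^3$ and $\nu\cdot\nu'\neq0$ on a dense set of pairs. Assumption 4 is trivial because $B=I$.

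In Case III, invert $P$ separately on transverse vectors and on the longitudinal $2\times2$ block. The denominators are $\mu|\xi|^2-\rho$ and $|\xi|^2-\rho/m$, and we obtain $\tau=l=1$ with
$$G(\xi)=\begin{pmatrix}0&-i\xi\\i\xi^\top&0\end{pmatrix}.$$
By linearity, every $G(\xi)$ lies in the span of the polar coefficients. The product $JG(\xi)JG(\xi')$ is a fixed nonzero multiple of $\operatorname{diag}(\xi\xi'^\top,\xi\cdot\xi')$. Distinct coordinate vectors $\xi,\xi'$ generate the whole upper $3\times3$ block. We then obtain the lower corner, and multiplication by $JG(\xi)$ gives both off-diagonal blocks. Again $B=I$.

In Case I with $B(D)u=e(u)$, we have $\tau=0$ and $l=2$. For a symmetric matrix $E$,
$$\Gamma_0(\xi)E=\operatorname{sym}\big(\xi\otimes A(\xi)^{-1}E\xi\big),\qquad G(\nu)E=c_0(\nu^\top E\nu)\,\nu\nu^\top.$$
The matrices $\nu\nu^\top$ span the traceless symmetric matrices, on which $J$ is a nonzero scalar. As in Case II, the products $JG(\nu)JG(\nu')$ span all endomorphisms of this subspace. This proves Assumption 3 when $B(D)u=\operatorname{dev}e(u)$, for which $\Gamma_0$ is the compression to that subspace.

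For the full strain, note that $\Gamma_0(\xi)I=\xi\xi^\top/(m\,\xi\cdot\xi)$. The coefficient of $\varepsilon^{-1}$ in $\Gamma_0(\nu+\varepsilon w)$ is therefore a symmetric map sending $I$ to a nonzero multiple of $\nu\nu^\top$. Both of its blocks between $\mathbb CI$ and the traceless matrices are nonzero. Together with the endomorphisms already found, it generates all matrices.

It remains to check Assumption 4 in Case I. The operator $2(\operatorname{dev}e)^*\operatorname{dev}e$ has symbol $A_1=|\xi|^2I+\frac13\xi\xi^\top$. Comparing transverse and longitudinal eigenvalues gives
$$A^2=\Big(\mu^2|\xi|^2I+\big(\tfrac34m^2-\mu^2\big)\xi\xi^\top\Big)A_1.$$
Hence $A^2=\rho^2Y_1B$ for a real operator $Y_1$ of order three. With $Y_2=-\rho^{-2}(A+\rho I)$, we get $Y_1B+Y_2P=I$.

*Step 2.* (Gap of the graded composite)

Let $|b|$ be small, and let $(\mathcal L-1)u=f$. Then $\mathcal P[b]U$ equals $\rho(b)f$, or $(\rho(b)f,0)$ in Case III. Korn's inequality bounds $\|u\|_{H^1}$ by a constant times $\|u\|+\|f\|$. In Case III, the additional unknown $p=m(b)\operatorname{div}u$ satisfies $\Delta p=-\operatorname{div}(\rho(b)(u+f))$, so $\|\nabla p\|\le\|\rho(b)(u+f)\|$. In all cases,
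$$\|U\|_{H^1}\le c_2(\|u\|+\|f\|),$$
with $c_2\geq1$ independent of $b$.

Apply Theorem 3 with $R=4c_2$. It gives $\|u\|\le\frac12\|u\|+O(h^{-25k})\|f\|$. Since $\mathcal L$ is self-adjoint,
$$\operatorname{dist}(1,\sigma(\mathcal L))\gtrsim h^{25k}.\tag{C.1}$$

*Step 3.* (Passage to two phases)

Fix a small $h$. The graded composite has mean volume fraction $\theta$. By (H3) and (H1), it is a limit of arrangements $\Omega_n$ with the same period cell, whose volume fractions tend to $\theta$. We make these fractions exactly $\theta$ by changing $\Omega_n$ inside a cube that shrinks slowly to a point. By locality, the limit is unchanged. Lemma C.2 shows that $\Omega_n$ has a gap at $\omega=1$ for large $n$.

Finally, approximate one such $\Omega_n$ almost everywhere by finite unions of boxes with the same volume, and apply (H1) and Lemma C.2 once more. $\square$

### C.2 Proof of Theorem 4

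Put $\rho=\rho_0+b$, $P=A-\omega^2\rho_0I$, $B=I$ and $\Phi(b)=-\omega^2bI$. Assumptions 1, 2 and 4 hold with $S_j=S_j'=O_j$, $\tau=2$ and $\Gamma_0=A^{-1}$. For isotropic $C$, Assumption 3 was checked above.

Otherwise, take $\Lambda=\det A$, $l=1$ and $G=\operatorname{adj}A$. The entries of $G$ have degree four, while $\Lambda$ is irreducible of degree six. A linear combination of these entries that vanishes on $Z$ must therefore vanish identically. So the polar coefficients span the same space as the matrices $A(\xi)^{-1}$ with real $\xi\neq0$. If these did not generate $\mathbb C^{3\times3}$, Burnside's theorem would give a proper common invariant subspace. Then $A(\xi)$ would be block triangular in a fixed basis, and $\Lambda$ would factor. This proves Assumption 3.

Take $s=j+9$, so that $\|b\|_{C^j}\lesssim h^9$, and choose $h$ to be a small multiple of $\delta^{1/9}$ with $1/h$ an integer. The argument for (C.1) gives the first claim with $\gamma=25k/9$. The density obtained is a weak limit of densities with values $\rho_0\pm\delta$, so Lemma C.2 gives the second claim.

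Reducible sextics form an algebraic set, so the last claim needs only one example. Consider the cubic tensor with $A_{ii}=|\xi|^2+\xi_i^2$ and $A_{ij}=\varepsilon\xi_i\xi_j$ for $i\neq j$. With $y_i=\xi_i^2$ and $\ell_i=y_1+y_2+y_3+y_i$,
$$\det A=\ell_1\ell_2\ell_3-\varepsilon^2(y_1y_2\ell_3+y_1y_3\ell_2+y_2y_3\ell_1)+2\varepsilon^3y_1y_2y_3.$$
At $\varepsilon=0$, this curve in the projective $y$-plane is a triangle. It avoids the coordinate points and meets the coordinate lines transversally at smooth points. Its nodes are the permutations of $(1,1,-3)$, where the coefficient of $\varepsilon^2$ is nonzero. For small $\varepsilon>0$, the curve is therefore smooth and retains these incidence properties. Its preimage under $y_i=\xi_i^2$ is a smooth plane sextic, which is irreducible. $\square$

### C.3 Auxiliary lemmas

**Lemma C.1.** *If $\mu_1\ne\mu_2$ and $\theta\in(0,1)$, there are two isotropic composites with volume fraction $\theta$ and different shear moduli.*

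*Proof.* For positive $\alpha\neq\beta$ and $f\in(0,1)$, the quantity
$$\Big(\frac{1-f}{\alpha+z}+\frac f{\beta+z}\Big)^{-1}-z=(1-f)\alpha+f\beta-\frac{f(1-f)(\alpha-\beta)^2}{f\alpha+(1-f)\beta+z}$$
is strictly increasing in $z>0$. If $\zeta_1\ne\zeta_2$, the two choices of matrix phase in (2.1) therefore give different shear moduli.

Suppose that $\zeta_1=\zeta_2$. As $\zeta$ is strictly increasing in both $\kappa$ and $\mu$, we have $\kappa_1\ne\kappa_2$. At fraction $\theta/2$, the two choices of matrix phase give the same shear modulus, strictly between $\mu_1$ and $\mu_2$, and different bulk moduli. One of these composites thus has both $\zeta\ne\zeta_2$ and $\mu\neq\mu_2$. Mix it with solid 2 to reach the fraction $\theta$, and apply the first argument. $\square$

**Lemma C.2.** *Let $(\rho_n,C_n)$ be uniformly bounded, uniformly positive and periodic with a common cell. Suppose that $\rho_n$ converges weakly to $\rho$ and that $C_n$ H-converges to $C$. Then a compact interval disjoint from $\sigma(\mathcal L)$ is disjoint from $\sigma(\mathcal L_n)$ for all large $n$.*

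*Proof.* Otherwise, along a subsequence, there are Bloch eigenfunctions $u_n$, normalized in $L^2$ on the cell, whose eigenvalues $\lambda_n$ converge to a point $\lambda$ of the interval. By Korn's inequality, they are bounded in $H^1_{\rm loc}$. Passing to a further subsequence, the quasimomenta converge, and $u_n\to u$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limit $u$ is nonzero and quasiperiodic.

The functions $\lambda_n\rho_nu_n$ converge to $\lambda\rho u$ weakly in $L^2_{\rm loc}$, and hence strongly in $H^{-1}_{\rm loc}$. By (H2), $-\operatorname{div}Ce(u)=\lambda\rho u$. Thus $\lambda\in\sigma(\mathcal L)$, a contradiction. $\square$
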